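\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{main}{Main~Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

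\begin{document}

\title[Discrete Multiple Hilbert Transforms]{Discrete multiple Hilbert transforms\\ associated with individual polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P:\Z^n\to\Z^d$ be a polynomial map with integer coefficients, and put
\[
\cH^P_{\vec N}f(x)=\sum_{1\le |t_1|\le N_1}\cdots\sum_{1\le |t_n|\le N_n}\frac{f(x-P(t))}{t_1\cdots t_n}.
\]
For all $n$ and $d$, we give a necessary and sufficient condition on the individual map $P$ for these operators to be bounded on $\ell^p(\Z^d)$ uniformly in $\vec N$. The condition is the same for all $1<p<\infty$. It asks for the vanishing of oscillatory integrals attached to faces of Newton polyhedra and weighted by Gauss sums. When it fails, the norms grow exactly like an integer power of a logarithm, with exponent independent of $p$. For graphs, the condition also characterizes the boundedness of the untruncated operator. Finally, no algorithm can decide whether the transforms associated with a given $P$ are bounded.
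\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\N=\{1,2,\dots\}$ and let $P:\Z^n\to\Z^d$ be a polynomial map with integer coefficients. Write $[t]=t_1\cdots t_n$. For $\vec N\in\N^n$, the truncated discrete multiple Hilbert transform along $P$ is
\[
\cH^P_{\vec N}f(x)=\sum_{t\in\Z^n,\ 1\le|t_i|\le N_i}\frac{f(x-P(t))}{[t]},\qquad x\in\Z^d .
\]
We want to know for which $P$ and $1<p<\infty$ one has
\begin{equation}\label{problem}
\sup_{\vec N\in\N^n}\big\|\cH^P_{\vec N}\big\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}<\infty .
\end{equation}
For $n=1$ this always holds, by the work of Ionescu and Wainger \cite{IW}. For $n\ge2$, three kinds of information enter, already when $d=1$.
\begin{itemize}
\item[(1)] \emph{Exponents.} The bound \eqref{problem} fails for $t_1t_2$ and holds for $t_1t_2+t_1^2t_2^2$.
\item[(2)] \emph{Congruences.} For $(t_1^2+t_1+1)t_2t_3$, the slices $t_1=1$ and $t_1=-1$ each produce logarithmic singularities of the multiplier. These cancel at the frequency $0$, but not at the frequency $1/3$.
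\item[(3)] \emph{Diophantine equations.} For $t_1t_2t_3+(t_1^2-c)(t_1t_2t_3)^2$ with $c\in\N$, the bound \eqref{problem} holds if and only if $c$ is not a square.
\end{itemize}

For the analogous integral operators, Kim \cite{K} solved the \emph{universal} problem, in which the exponents are fixed and boundedness is required for all coefficients. Here we solve the \emph{individual} problem, in which the coefficients are fixed too, for the discrete operators. This problem was raised by Kim and Song \cite{KS1,KS2}. We attach to $P$ an integer $\kappa(P)\in\{0,\dots,n-1\}$ and prove that
\[
1+\max_{N_1,\dots,N_n\le N}\big\|\cH^P_{\vec N}\big\|_{\ell^p\to\ell^p}\approx(\log N)^{\kappa(P)}\qquad(1<p<\infty,\ N\ge3).
\]

\medskip
\noindent{\bf Scheme and Organization.}
In \cite{K} and \cite{KS1} the dyadic pieces of the multiplier are summed in absolute value. This cannot detect cancellation between different pieces, which an individual theorem has to allow. We proceed in three steps instead.
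\begin{itemize}
\item[(1)] We regard the pieces as a function of the logarithmic scale $x\in\R^n$, and differentiate once along every direction that is normal to a hyperplane spanned by exponents. For every $P$ and every frequency, the result is below $e^{-L}$ outside a bounded number of balls of radius $O(L)$.
\item[(2)] It follows that the transforms with the \emph{twisted} kernel $\prod|t_j|^{i\tau_j}/t_j$ are bounded on $\ell^p$ for every $P$, provided that $\tau$ avoids finitely many hyperplanes.
\item[(3)] Our condition forces the moments of the function in (1) to vanish, up to small errors, on its clusters of balls. This allows us to approximate $\cH^P_{\vec N}$ by finite sums of twisted transforms whose coefficients are multipliers of Ionescu--Wainger type.
\end{itemize}
Section \ref{sprof} defines $\kappa(P)$, and Section \ref{smain} contains the results and their background. Section \ref{sprel} collects the tools. Step (1) is carried out in Section \ref{sdec}, step (2) in Section \ref{stw}, and step (3) in Sections \ref{smom} and \ref{ssuf}. Section \ref{snec} proves necessity, and Section \ref{scor} deduces the remaining results.

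\medskip
\noindent{\bf Notations.}
We put $e(u)=e^{2\pi iu}$. The norm of the operator with Fourier multiplier $m$, on $\ell^p$ or on $L^p$, is $\|m\|_{M_p}$. For $T\subset\{1,\dots,n\}$ we view $\R^T$ as a coordinate subspace of $\R^n$. For $y,v\in\R^T$ and $\lambda>0$ we write
\[
[y]=\prod_{i\in T}y_i,\qquad \Log y=(\log|y_i|)_{i\in T}\in\R^T,\qquad \lambda^vy=(\lambda^{v_i}y_i)_{i\in T}.
\]
Empty products equal $1$. In any dimension $k$, the letter $\chi$ denotes a fixed smooth function with $0\le\chi\le1$, supported in $[-\frac12,\frac12]^k$ and equal to $1$ on $[-\frac14,\frac14]^k$. Constants $C,c>0$ and those implied by $\lesssim$, $\approx$, $O(\cdot)$ may depend on $P$, on $p$ and on fixed auxiliary choices. They never depend on the frequency or the truncation of a sum.

\section{Profiles and Their Cross Sections}\label{sprof}

\subsection{Profiles}
\begin{definition}[Box]
A \emph{box} in $\R^T$ is a set $B=\{y:|y_i|\in I_i \text{ for } i\in T\}$, where the \emph{sides} $I_i\subset(0,\infty)$ are intervals. A side may be a point or may be unbounded.
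\end{definition}

Split $\{1,\dots,n\}$ into a set $S$ of frozen variables and a set $T$ of free variables. Given $a\in\N^S$ and $\sigma\in\{\pm1\}^S$, substitute $t_i=\sigma_ia_i$ for $i\in S$ and write
\begin{equation}\label{frozen}
P(\sigma a,u)=\sum_{\m}c_{\sigma,\m}\,u^{\m},\qquad u\in\R^T,\quad c_{\sigma,\m}\in\Z^d .
\end{equation}
For $\theta\in\Q^d$ with denominator $q$, the corresponding Gauss sum is
\[
G_\sigma(\theta)=q^{-|T|}\sum_{u\in(\Z/q\Z)^T}e\big(\theta\cdot P(\sigma a,u)\big).
\]

\begin{definition}[Profile]\label{dprof}
Let $T\neq\emptyset$, $a\in\N^S$, $\theta\in\Q^d$ and $v\in\N^T$, and let $\beta(\epsilon)=\sum_{k\ge1}\epsilon^k\beta_k$ be a polynomial curve in $\R^d$. Put
\[
Q_\sigma(y)=\lim_{\epsilon\to0^+}\beta(\epsilon)\cdot P(\sigma a,\epsilon^{-v}y)
\]
for those $\sigma$ for which this limit of polynomials exists. The function
\[
E(y)=\sum_{\sigma:\ Q_\sigma\text{ exists}}[\sigma]\,G_\sigma(\theta)\,e(Q_\sigma(y)),\qquad y\in\R^T,
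\]
taken together with its phases $Q_\sigma$, is called a \emph{profile} of $P$.
\end{definition}

The phases can be read off from Newton polyhedra. Comparing powers of $\epsilon$ shows that $Q_\sigma$ exists if and only if, for every $k$, all exponents $\m$ of $\beta_k\cdot P(\sigma a,\cdot)$ satisfy $v\cdot\m\le k$. In that case
\begin{equation}\label{face}
Q_\sigma(y)=\sum_{k\ge1}\ \sum_{v\cdot\m=k}(\beta_k\cdot c_{\sigma,\m})\,y^{\m}.
\end{equation}
So $Q_\sigma$ is a sum of face polynomials with the common outer normal $v$.

\subsection{Cross Sections}
\begin{definition}[Degenerate Profile]
A profile is \emph{degenerate} in the direction $w\in\Z^T\setminus\{0\}$ if $w\cdot\m=0$ for every exponent $\m$ of each of its phases.
\end{definition}

A degenerate profile is invariant under $y\mapsto\lambda^wy$, and we integrate it across the orbits. Let $w_j\ne0$, let $\phi\in C_c^\infty(\R^T)$, and let $B$ be a box with $I_i=(0,\infty)$ whenever $w_i\neq0$. The \emph{cross section integral} is
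\begin{equation}\label{cross}
\cJ_R=\sum_{y_j=\pm1}\int 1_B(y)\,E(y)\,\phi\Big(\frac{\Log y}{R}\Big)\frac{\prod_{i\in T\setminus\{j\}}dy_i}{[y]},\qquad R\ge1 .
\end{equation}

\begin{definition}[Order]
The \emph{order} $\kappa(P)$ is the least integer $\kappa\ge0$ such that every cross section integral of every degenerate profile of $P$ is $o(R^\kappa)$ as $R\to\infty$.
\end{definition}

No uniformity in $E$, $B$ or $\phi$ is required. If $|T|=1$, a degenerate profile is constant and $\cJ_R=0$. If $|T|\ge2$, the uniform bound of Stein and Wainger \cite{SW1} for $\int_{a<|y|<b}e(Q(y))\,dy/y$, used in one variable, gives $\cJ_R=O(R^{|T|-2})$. Hence $\kappa(P)\le n-1$. Note also that a phase which is even in some variable contributes nothing to $\cJ_R$.

\begin{exam}\label{exmono}
Let $E=e(c\,y_1^{m_1}y_2^{m_2})$ with $c\ne0$ and $m_1,m_2$ odd, and let $j=2$. Then
\[
\cJ_R=4i\int_0^\infty\sin(2\pi cy^{m_1})\,\phi\Big(\frac{\log y}R,0\Big)\frac{dy}y\ \longrightarrow\ \frac{2\pi i\sgn c}{m_1}\,\phi(0).
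\]
\end{exam}

\begin{exam}
For $P=(t_1^2+t_1+1)t_2t_3$ take $S=\{1\}$, $a=1$, $v=(1,1)$ and $\beta=\epsilon^2$. Then $E=G_+(\theta)e(3y_2y_3)-G_-(\theta)e(y_2y_3)$, and $\cJ_R\to2\pi i\,(G_+(\theta)-G_-(\theta))\phi(0)$. The limit vanishes at $\theta=0$, but $G_+(1/3)=1$ and $G_-(1/3)=1/3$. Thus $\kappa(P)\ge1$.
\end{exam}

\section{Main Theorems and Background}\label{smain}

\subsection{Statement of Main Results}
Throughout this subsection $n\ge2$, and $P:\Z^n\to\Z^d$ is any polynomial map with integer coefficients.

\begin{main}\label{M1}
The following are equivalent.
\begin{itemize}
\item[(a)] The bound \eqref{problem} holds for some $p\in(1,\infty)$.
\item[(b)] The bound \eqref{problem} holds for all $p\in(1,\infty)$.
\item[(c)] The cross section integrals of all degenerate profiles of $P$ tend to zero, that is, $\kappa(P)=0$.
\end{itemize}
\end{main}

This is a consequence of the following growth law.

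\begin{main}\label{M2}
For $1<p<\infty$ and $N\ge3$,
\[
1+\max_{N_1,\dots,N_n\le N}\big\|\cH^P_{\vec N}\big\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}\approx(\log N)^{\kappa(P)},
\]
with constants depending only on $P$ and $p$.
\end{main}

We next remove the truncation. We call $P$ a \emph{graph} if its first $n$ components are $t_1,\dots,t_n$.

\begin{corollary}\label{cgraph}
Let $1<p<\infty$.
\begin{itemize}
\item[(1)] For every $P$ and $f\in\ell^1(\Z^d)$, the functions $\cH^P_{\vec N}f$ converge in $\ell^p$ as $\min N_i\to\infty$. Denote the limit by $\cH^Pf$.
\item[(2)] If $\kappa(P)=0$, the convergence holds for all $f\in\ell^p$, and $\cH^P$ is bounded on $\ell^p$.
\item[(3)] If $P$ is a graph, then $\cH^P$ is bounded on $\ell^p$ if and only if $\kappa(P)=0$.
\end{itemize}
\end{corollary}

With two parameters the criterion becomes a parity condition. An exponent $\m$ of a polynomial is an \emph{upper vertex} if, for some $v\in\N^n$, it is the unique exponent maximizing $v\cdot\m$.

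\begin{corollary}\label{ctwo}
Let $n=2$. If for some $\xi\in\R^d$ the polynomial $\xi\cdot P$ has an upper vertex with two odd entries, then $\kappa(P)=1$. Otherwise $\kappa(P)=0$.
\end{corollary}

\begin{remark}
Part (3) of Corollary \ref{cgraph} needs the graph assumption. For $P=t_1t_2^3-t_1^3t_2$ the substitution $(t_1,t_2)\mapsto(t_2,-t_1)$ gives $\cH^P=0$, although $\kappa(P)=1$. We do not classify the non-graph maps for which $\cH^P$ is bounded while its truncations are not.
\end{remark}

Condition (c) involves infinitely many frozen values $a$. The last theorem shows that for large $n$ it cannot be replaced by any finite test on the exponents and coefficients.

\begin{main}\label{M3}
Let $n\ge3$, let $F\in\Z[t_1,\dots,t_{n-2}]$ be even in each variable, and put
\[
P_F(t)=[t]+F(t_1,\dots,t_{n-2})\,[t]^2 .
\]
Let $P$ be either $P_F$ or its graph $(t,P_F(t))$. Then \eqref{problem} holds if and only if $F$ has no zero in $\N^{n-2}$. Consequently, for every sufficiently large fixed $n$, no algorithm decides from $P$ whether \eqref{problem} holds. The same is true of the $\ell^p$ boundedness of $\cH^P$ for graphs.
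\end{main}

\subsection{Background}
Multiple Hilbert transforms along surfaces in $\R^d$ go back to Nagel and Wainger \cite{NW} and to Ricci and Stein \cite{RS}. Newton polyhedra entered with the two-parameter theorem of Carbery, Wainger and Wright \cite{CWW}, which was developed further by Patel \cite{Pa} and by Pramanik and Yang \cite{PY}. For triple transforms along graphs, Carbery, Wainger and Wright \cite{CWW3} found that the coefficients matter, and they proved an individual $L^2$ theorem under additional hypotheses. Kim \cite{K} obtained the universal theorem in all dimensions. His criterion imposes evenness on faces of low rank whose cones overlap. The common normal in \eqref{face} and our notion of degeneracy are the counterparts of these two requirements. Scaling limits and integrals of the type \eqref{cross} appear in his proof of necessity.

On $\Z^d$, the one-parameter theory is due to Arkhipov and Oskolkov \cite{AO}, Stein and Wainger \cite{SW2}, and Ionescu and Wainger \cite{IW}. Garaev \cite{G} showed that the multiplier for $t_1t_2$ is unbounded. The circle method for multi-parameter \emph{averages} was developed by Bourgain, Mirek, Stein and Wright \cite{BMSW}, and for general polynomial maps by Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKLMSW}. The results closest to ours are the following two.

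\begin{theorem}[Kim and Song \cite{KS1}]
Let $P=(t_1,t_2,P_3(t_1,t_2))$. Then \eqref{problem} holds for $p=2$ if and only if no upper vertex of $P_3$ has two odd entries. In that case $\cH^P$ is bounded on $\ell^p$ for $1<p<\infty$.
\end{theorem}

\begin{theorem}[Kim and Song \cite{KS2}]
Let $P=(t^{\m})_{\m\in\Lambda}$, where some subset of $\Lambda$ has a sum with all entries odd. Then \eqref{problem} holds for $p=2$ if and only if each $\m\in\Lambda$ has at most one odd entry. In that case $\cH^P$ is bounded on $\ell^p$ for $1<p<\infty$.
\end{theorem}

Problem \eqref{problem} for general $P$, with $n=p=2$, is posed in \cite{KS1}. Question 1.1 of \cite{KS2} asks, for all $n$, whether $\cH^P$ exists and when it is bounded. The authors note there that necessity was open even for two-parameter graphs. Corollary \ref{cgraph} answers the first part for all maps and the second for all graphs. Main Theorem \ref{M1} answers the second part for all maps when boundedness is understood uniformly in the truncation, as in \cite{K}.

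Our $\ell^p$ arguments use the scheme of \cite{IW}, in which a rapid gain on $\ell^2$ is interpolated with a slow loss on $\ell^p$. Representing Gauss sums by an averaging operator is a familiar device; see \cite{MST}. Localizing at vertices by differentiating along edges is suggested by Brion's formula for polyhedra \cite{Br}.

\section{Preliminary Estimates}\label{sprel}

Fix $D\ge\max(1,\deg P)$. Let $\Gamma$ be the set of multi-indices in $n$ variables with $1\le|\m|\le D$, and let $\Gamma_T=\Gamma\cap\R^T$. For $\eta\in\R^{\Gamma_T}$ put $Q_\eta(u)=\sum\eta_\m u^\m$. In Sections \ref{sprel}, \ref{sdec} and \ref{stw} we allow $n=1$.

\subsection{Exponential Sums}
The following form of Weyl's inequality is known; see \cite{T}. We include its reduction to one variable. Here $\|\cdot\|$ is the distance to the nearest integer.

\begin{lemma}\label{weyl}
There is an integer $C_0=C_0(n,D)\ge D$ with the following property. Let $0<\delta\le\frac12$, $X=\delta^{-C_0}$ and $N_i\ge X$ for $i\in T$. Suppose that $|\sum_{u\in\Pi\cap\Z^T}e(Q_\eta(u))|\ge\delta\prod N_i$ for a rectangle $\Pi\subset\prod[-N_i,N_i]$. Then there is an integer $1\le q\le X$ with $\|q\eta_\m\|\le XN^{-\m}$ for all $\m\in\Gamma_T$.
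\end{lemma}

\begin{proof}
For one variable this is the classical inequality, see \cite[Section 4]{GT}. Let $|T|\ge2$, fix $i\in T$, and write $u=(u_i,u')$. For $\gtrsim\delta N_i$ values of $u_i$ the sum in $u'$ is $\gtrsim\delta\prod_{j\ne i}N_j$. By induction and pigeonholing, one $q\le\delta^{-C}$ serves for $\delta^CN_i$ of these values. At these values, the coefficient $f(u_i)$ of a nonconstant monomial $(u')^{\m'}$ in $qQ_\eta$ satisfies $\|f(u_i)\|\le\varepsilon:=\delta^{-C}N^{-\m'}$.

If $C_0$ is large, $\varepsilon$ is much smaller than the density of these values. The Erd\H os--Tur\'an inequality and the one-variable case then give $q'\le\delta^{-C}$ with $q'f=f_0+f_1$, where $f_0\in\Z[u_i]$ and $|f_1|\le\delta^{-C}$ on $[-N_i,N_i]$. At $\delta^CN_i$ of our values, $f_1$ is within $q'\varepsilon$ of one and the same integer. Choose $D+1$ of them that are $\delta^CN_i$-separated. Lagrange interpolation shows that the coefficient of $u_i^k$ in $q'f$ is within $\delta^{-C}\varepsilon N_i^{-k}$ of an integer for $0\le k\le D$. Do this for all $\m'$ and $i$, and multiply the denominators.
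\end{proof}

Let $G(\vartheta)=\lim_{N\to\infty}N^{-|T|}\sum_{u\in\{1,\dots,N\}^T}e(Q_\vartheta(u))$. This is a Gauss sum for rational $\vartheta$, and is zero otherwise. By Lemma \ref{weyl},
\begin{equation}\label{gauss}
|G(\vartheta)|\le\delta\quad\text{unless $q\vartheta\in\Z^{\Gamma_T}$ for some $1\le q\le X$.}
\end{equation}
We extend $G_\sigma$ to all $\theta\in\R^d$ by $G_\sigma(\theta)=e(\theta\cdot c_{\sigma,0})\,G\big((\theta\cdot c_{\sigma,\m})_{\m\in\Gamma_T}\big)$.

Let $\phi$ range over a bounded set of smooth functions supported in $[-1,1]^T$, and let $B\subset\R^T$ be any box. The van der Corput estimate for polynomials \cite[Proposition 2.1]{SW3} gives, after rescaling,
\begin{equation}\label{vdc}
\Big|\int_Be(Q_\gamma(y))\,\phi(x-\Log y)\frac{dy}{[y]}\Big|\lesssim\Big(1+\max_\m|\gamma_\m|e^{\m\cdot x}\Big)^{-1/D}.
\end{equation}

\begin{lemma}\label{arc}
Let $\delta,X$ be as in Lemma \ref{weyl}, let $\eta=\vartheta+\gamma\in\R^{\Gamma_T}$, and let $e^{x_i}\ge X^3$ for $i\in T$. Assume that for all $\m\in\Gamma_T$ and all integers $b$ and $1\le q\le X$,
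\begin{equation}\label{exact}
|q\eta_\m-b|\le Xe^{-\m\cdot x}\quad\text{implies}\quad q\vartheta_\m=b .
\end{equation}
Then
\[
\sum_{u\in B\cap\Z^T}e(Q_\eta(u))\frac{\phi(x-\Log u)}{[u]}=G(\vartheta)\int_Be(Q_\gamma(y))\,\phi(x-\Log y)\frac{dy}{[y]}+O(\delta).
\]
\end{lemma}

\begin{proof}
Suppose first that $q\vartheta$ is integral for some $q\le X$ and that $|\gamma_\m|\le Xe^{-\m\cdot x}$ for all $\m$. Split the sum into residue classes modulo $q$. In the variables $e^{-x_i}u_i$ we get Riemann sums of mesh at most $X^{-2}$, over rectangles, for a function with Lipschitz constant $O(X)$. The error is $O(X^{-1})$.

In the opposite case the main term is $O(\delta)$, by \eqref{gauss} or \eqref{vdc}. The sum is also $O(\delta)$, since otherwise partial summation, Lemma \ref{weyl} and \eqref{exact} would put us in the first case.
\end{proof}

\subsection{Walls and Vertices}
Let $W\subset\Z^n$ contain exactly one primitive normal vector of each linear hyperplane spanned by elements of $\Gamma$. For $n=1$ let $W=\{1\}$. Put
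\[
r=|W|\ge n,\qquad \cD=\prod_{w\in W}(w\cdot\nabla).
\]
Since $\Gamma$ contains the unit vectors, a subset of $\Gamma_T$ that does not span $\R^T$ is orthogonal to some $w\in W\cap\R^T$.

Fix a smooth $\psi\ge0$ of integral $1$, supported in the unit ball of $\R^n$. For a bounded function $E$ on $\R^T$ and a box $B\subset\R^T$, define
\[
\nu[E,B](x)=\int_BE(y)\,(\cD\psi)(x-\Log y)\frac{dy}{[y]},\qquad x\in\R^n .
\]
The \emph{walls} of $B$ are the hyperplanes $x_i=\log\rho$ in $\R^T$, where $\rho\in(0,\infty)$ is an endpoint of $I_i$. The walls of $\gamma\in\R^{\Gamma_T}$ are the hyperplanes $\m\cdot x+\log|\gamma_\m|=0$ with $\gamma_\m\ne0$. A \emph{vertex} is the intersection of $|T|$ of these walls with independent normals. The set $V(\gamma,B)$ of vertices has $O(1)$ elements.

\begin{lemma}\label{vertex}
We have $|\nu[e(Q_\gamma),B](x)|\lesssim e^{-c\dist(x,V(\gamma,B))}$, uniformly in $\gamma$ and $B$. If there is no vertex, the left side vanishes.
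\end{lemma}

\begin{proof}
The function is bounded, and it vanishes unless $|x_i|\le1$ for $i\notin T$. Let $\rho\le\dist(x,V(\gamma,B))$ be large. If $c_1$ is small, the normals of the walls within distance $c_1\rho$ of $x$ cannot span $\R^T$. So they are all orthogonal to some $w\in W\cap\R^T$.

For each of the other walls of $\gamma$, the number $|\gamma_\m|e^{\m\cdot x}$ is at least $e^{c\rho}$ or at most $e^{-c\rho}$. If the former ever occurs, use \eqref{vdc}. Otherwise discard these monomials, at the cost $O(e^{-c\rho})$. The distant walls of $B$ do not meet the support of the integrand. In the coordinates $\Log y$, on each orthant, we are left with the integral of a function that is constant along $w$ against the $w$-derivative of a test function. This is zero.
\end{proof}

\subsection{Basic $L^p$ Estimates}
We quote two theorems.

\begin{theorem}[{\cite[Theorem 7.1]{RS}}]\label{tRS}
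The maximal operator
\[
f\mapsto\sup_{\rho_1,\dots,\rho_n>0}\frac1{[\rho]}\int_{\{|y_i|\le\rho_i\}}\big|f\big(\,\cdot-(y^\m)_{\m\in\Gamma}\big)\big|\,dy
\]
is bounded on $L^p(\R^\Gamma)$ for $1<p\le\infty$.
\end{theorem}

Put $\varepsilon_R=e^{-\sqrt R}$ and $\chi_R=\chi(\cdot/\varepsilon_R)$. The next statement is \cite[Theorem 1.5]{IW}, with the parameters $N$ and $\delta$ of that theorem equal to $R^{AC_0}$ and $1/(4AC_0)$. We have weakened the bound, a power of $\log R$, to $R$.

\begin{theorem}[Ionescu and Wainger]\label{tIW}
Let $k,A\in\N$. For every large integer $R$ there is a $\Z^k$-periodic set $\cR\subset\Q^k$ with the following properties. It contains all points of denominator at most $R^{AC_0}$, and all its points have denominator at most $e^{R^{1/4}}$. If $m$ is supported in $[-\varepsilon_R/2,\varepsilon_R/2]^k$ and $\|m\|_{M_q(\R^k)}\le B_q$ for all $1<q<\infty$, then
\[
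\Big\|\sum_{\vartheta\in\cR}m(\cdot-\vartheta)\Big\|_{M_p}\le CR\qquad(1<p<\infty)
\]
as a multiplier on $\ell^p(\Z^k)$, where $C$ depends only on $k$, $A$, $p$ and the numbers $B_q$.
\end{theorem}

Distinct points of $\cR$ are at distance at least $e^{-2R^{1/4}}$, so these translates have disjoint supports.

\begin{lemma}\label{interp}
Let $m$ be a bounded periodic multiplier, $h\ge2$ and $\alpha\ge0$. Suppose that for every $A$ and every integer $R\ge\max(h,C_A)$ there is $m_R$ with
\[
\|m-m_R\|_\infty\le C_AR^{-A},\qquad\|m_R\|_{M_q}\le C_{A,q}R^\alpha\quad(1<q<\infty).
\]
Then $\|m\|_{M_p}\le Ch^\alpha$ for $1<p<\infty$, where $C$ depends only on $p$, $\alpha$ and the constants above.
\end{lemma}

\begin{proof}
Interpolate between $2$ and an exponent $q$ beyond $p$. For $A$ large this gives $\|m_{2R}-m_R\|_{M_p}\lesssim R^{-1}$. Sum over $R=2^kR_0$, where $R_0$ is the least admissible integer.
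\end{proof}

\section{Vertex Type Decompositions}\label{sdec}

For a bounded box $B\subset\R^n$ and $\xi\in\R^d$, put
\[
M_B(\xi)=\sum_{t\in B\cap\Z^n}\frac{e(\xi\cdot P(t))}{[t]},\qquad
\nu_{B,\xi}(x)=\sum_{t\in B\cap\Z^n}\frac{e(\xi\cdot P(t))}{[t]}(\cD\psi)(x-\Log t).
\]
Clearly $|\nu_{B,\xi}|\lesssim1$. The multiplier of $\cH^P_{\vec N}$ is of the form $M_B$. Conversely, each $M_B$ is a signed sum of at most $2^n$ such multipliers.

Freezing the variables of size at most $e^{O(L)}$ creates exponentially many sums, each with its own vertices. We show that all these vertices fall into a bounded number of balls of radius $O(L)$.

\begin{lemma}\label{greedy}
Let $z\in\R^k$ and $h\ge1$, and let $\mathcal L\subset\Z^k\setminus\{0\}$ consist of vectors of length at most $e^h$. There are independent $\ell_1,\ell_2,\ldots\in\mathcal L$ with $|\ell_1\cdot z|\le|\ell_2\cdot z|\le\cdots$ such that every $\ell\in\mathcal L$ has an index $j(\ell)$ for which
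\[
\ell=\sum_{j\le j(\ell)}\alpha_j\ell_j,\qquad|\alpha_j|\le e^{Ch},\qquad|\ell_{j(\ell)}\cdot z|\le|\ell\cdot z|\le e^{Ch}|\ell_{j(\ell)}\cdot z| .
\]
Here $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $\ell_j$ minimize $|\ell\cdot z|$ among the $\ell\in\mathcal L$ outside the span of $\ell_1,\dots,\ell_{j-1}$. Let $j(\ell)$ be the first $j$ such that $\ell$ lies in the span of $\ell_1,\dots,\ell_j$. The lower bound follows from minimality, and the other bounds from Cramer's rule.
\end{proof}

\begin{proposition}\label{struct}
Let $K$ be any sufficiently large constant. Given $B$, $\xi$ and $L\ge1$, there are a set $Z\subset\R^n$ of $O(1)$ points, with $0\in Z$, and a representation
\begin{equation}\label{rep}
\nu_{B,\xi}(x)=\sum_\iota\frac1{[a]}\,\nu[E_\iota,B_\iota](x-\Log a)+O(L^ne^{-L}),\qquad\sum_\iota\frac1{[a]}\lesssim L^n .
\end{equation}
Each index $\iota$ carries a splitting $(S,T)$, a number $h\in[L,K^nL]$, and a point $a\in\N^S$ with $a_i\le e^h$. If $T=\emptyset$, then $\nu[E_\iota,B_\iota]$ stands for a bounded multiple of $\cD\psi$. If $T\ne\emptyset$, then:
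\begin{itemize}
\item[(1)] $B_\iota\subset\R^T$ is a box on which $|y_i|\ge e^{Kh}$ for all $i\in T$;
\item[(2)] $E_\iota=\sum_\sigma[\sigma]G_\sigma(\theta)e(Q_{\gamma_\sigma})$, where $\theta\in\Q^d$, $\gamma_{\sigma,\m}=\beta\cdot c_{\sigma,\m}$ for some $\beta\in\R^d$, and $|\gamma_{\sigma,\m}|\le e^{-Kh/2}$;
\item[(3)] all points of $V(\gamma_\sigma,B_\iota)$ lie within $O(L)$ of $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $\xi\in[0,1]^d$. Cut each side of $B$ at the points $e^{K^kL}$, $0\le k\le n+1$. For each of the resulting $O(1)$ boxes, one of the $n+1$ ranges $[e^{K^kL},e^{K^{k+1}L})$ contains none of the $n$ sides. Put $h=K^kL$. Let $S$ index the sides below this range and $T$ those above it, and let $B_\iota$ be the box in $\R^T$ with the latter sides. Now fix $|t_i|=a_i$ for $i\in S$. This produces the indices $\iota$, and $\sum1/[a]\lesssim L^n$.

Let $T\ne\emptyset$. Below, $C$ is independent of $K$. We have $|c_{\sigma,\m}|\le e^{Ch}$. Put $\delta=e^{-h}$ and $X=\delta^{-C_0}$. Call $(\ell,b)\in\Z^d\times\Z$ a \emph{relation} if $\ell=qc_{\sigma,\m}$ for some $1\le q\le X$, some $\sigma$ and some $\m\in\Gamma_T$, and
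\[
|\xi\cdot\ell-b|\le Xe^{1-Kh}.
\]
Choose a maximal family of relations $(\ell_j,b_j)$ with the $\ell_j$ independent. Solve the system $\beta\cdot\ell_j=\xi\cdot\ell_j-b_j$ by Cramer's rule, with the free coordinates set to zero. Then $|\beta|\le e^{(C-K)h}$, and each $\gamma_{\sigma,\m}=\beta\cdot c_{\sigma,\m}$ has the form
\begin{equation}\label{height}
\gamma_{\sigma,\m}=\frac{\ell'\cdot(\xi,1)}{q'},\qquad\ell'\in\Z^{d+1},\quad q'\in\N,\quad|\ell'|,\,q'\le e^{Ch}.
\end{equation}

Put $\theta=\xi-\beta$. For any relation $(\ell,b)$, the number $\theta\cdot\ell-b$ is rational with denominator at most $e^{Ch}$, and its size is at most $e^{(C-K)h}$. So it vanishes if $K$ is large. Thus \eqref{exact} holds for $\eta_\m=\xi\cdot c_{\sigma,\m}$ and $\vartheta_\m=\theta\cdot c_{\sigma,\m}$ whenever $x_i\ge Kh-1$ for all $i\in T$. For other $x$ both the sum and the integral over $B_\iota$ vanish. Since $e(\beta\cdot c_{\sigma,0})=1+O(\delta)$, Lemma \ref{arc} yields \eqref{rep}, except that $\theta$ may be irrational.

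To correct this, let $\theta'\to\theta$ through rational points, keeping fixed those numbers $\theta\cdot c_{\sigma,\m}$ that are rational. The denominators of the others tend to infinity, so $G_\sigma(\theta')\to G_\sigma(\theta)$ by \eqref{gauss}. We may therefore replace $\theta$ by $\theta'$ at the cost $O(\delta)$, leaving $\beta$ unchanged.

Finally, apply Lemma \ref{greedy} to $z=(\xi,1)$ and all nonzero integer vectors of length at most $e^{CK^nL}$. By \eqref{height}, the finite numbers $\log|\gamma_{\sigma,\m}|$, for all $\iota$ together, lie within $O(L)$ of a set with at most $d+1$ elements. The walls of $B_\iota$ come from walls of $B$ or pass within $O(L)$ of the origin. Hence the constant terms of all walls lie within $O(L)$ of a set of $O(1)$ numbers. Their normals belong to $\Gamma$, so (3) follows.
\end{proof}

Using Proposition \ref{struct} with $CL$ in place of $L$, together with Lemma \ref{vertex}, we obtain for every $P$
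\begin{equation}\label{nusparse}
\big|\{x\in\R^n:|\nu_{B,\xi}(x)|>e^{-L}\}\big|\lesssim L^n\qquad(L\ge1).
\end{equation}

\section{Vanishing Moments}\label{smom}

\subsection{From Cross Sections to Moments}
By Lemma \ref{vertex}, $\nu[E,B]$ decays exponentially for every profile $E$ and every box $B$. Let $\kappa^*$ be the least integer $\ge0$ such that
\begin{equation}\label{moments}
\int_{\R^n}\nu[E,B](x)\,x^\n\,dx=0\quad\text{for all profiles $E$, all boxes $B$, and $|\n|<r-\kappa^*$.}
\end{equation}
We shall see in Section \ref{snec} that $\kappa^*=\kappa(P)$.

\begin{proposition}\label{kstar}
We have $\kappa^*\le\kappa(P)$. In particular $\kappa^*<r$.
\end{proposition}

\begin{proof}
Let $l<r-\kappa(P)$ and $\nu=\nu[E,B]$. We must show that the homogeneous polynomial $z\mapsto\int\nu(x)(z\cdot x)^l\,dx$ is zero. Its degree is less than $r$, so it suffices to show that it vanishes on each of the $r$ hyperplanes $w^\perp$, $w\in W$.

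Fix $z\perp w$ and $j$ with $w_j\ne0$. Write $\cD=(w\cdot\nabla)\cD'$, and define $\nu'[E,B]$ with $\cD'$ in place of $\cD$. The function
\[
\Theta_R(x)=(z\cdot x)^l\,\chi\big((x-x_jw/w_j)/R\big)=R^l\Theta_1(x/R)
\]
is constant along $w$. Integrating along $w$ first, we get
\begin{equation}\label{ends}
\int\nu\,\Theta_R=|w_j|\int_{\{x_j=0\}}(\nu'_+-\nu'_-)\Theta_R,\qquad\nu'_\pm(x)=\lim_{s\to\pm\infty}\nu'[E,B](x+sw).
\end{equation}
We need this to tend to zero as $R\to\infty$. If $w\notin\R^T$, then $\nu'_\pm=0$. Let $w\in\R^T$. By \eqref{vdc}, $\nu'_\pm=\nu'[E_\pm,B_\pm]$. Here $B_\pm$ is empty or is a box invariant under $y\mapsto\lambda^wy$. The function $E_\pm$ arises from $E$ on replacing $Q_\sigma(y)$ by $\lim_{\lambda\to\infty}Q_\sigma(\lambda^{\pm w}y)$ and dropping the terms without a limit. It is the profile with data $\beta(\epsilon^k)$ and $kv\pm w$ for a large integer $k$, and it is degenerate in the direction $w$.

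Convolution commutes with passing to the quotient by $\R w$. So, after integration by parts, $\int_{\{x_j=0\}}\nu'_\pm\Theta_R$ is $(-1)^{r-1}R^{l-r+1}$ times the integral \eqref{cross} for $E_\pm$, $B_\pm$ and the test function
\[
\phi_R(x)=\int\psi(u)\,(\cD'\Theta_1)(x+u/R)\,du .
\]
On $\{x_j=0\}$, Taylor's formula gives $\phi_R=\sum_{i<n}R^{-i}\phi^{(i)}+O(R^{-n})$, with smooth $\phi^{(i)}$ independent of $R$ and all terms supported in a fixed compact set. Hence \eqref{ends} is $R^{l-r+1}\big(o(R^{\kappa(P)})+O(R^{-1})\big)$, which tends to zero.
\end{proof}

\subsection{Approximation by Profiles}
\begin{proposition}\label{atoms}
For every bounded box $B$, every $\xi$ and every $L\ge1$, we have $\nu_{B,\xi}=\nu_L+O(e^{-L/2})$, where $\nu_L$ is a sum of $O(1)$ bounded functions. Each of them is supported in a ball of radius $O(L)$ and has vanishing moments of degree less than $r-\kappa^*$.
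\end{proposition}

\begin{proof}
We use \eqref{rep}. It suffices to write each $\nu[E_\iota,B_\iota]$, up to $O(e^{-h})$, as a sum of functions with these vanishing moments, each supported within $O(L)$ of one point of $Z$. Indeed $|\Log a|\lesssim L$, and we can then group all the functions according to the points of $Z$. For $T=\emptyset$ there is nothing to prove, since the moments of $\cD\psi$ of degree less than $r$ vanish. Let $T\ne\emptyset$. Below, $C$ and $C_1$ are independent of $K$ and of a large constant $K_1$.

\smallskip\noindent{\bf Step 1: a gap.}
Let $V=\bigcup_\sigma V(\gamma_\sigma,B_\iota)$. Apply Lemma \ref{greedy} to $\beta$ and the nonzero vectors $c_{\sigma,\m}$, $\m\in\Gamma_T$. Put $\lambda_j=-\log|\ell_j\cdot\beta|$, so that $\infty\ge\lambda_1\ge\lambda_2\ge\dots\ge Kh/2$. Consider the numbers
\[
|z-z'|,\qquad|\m\cdot z-\lambda_j|,\qquad\text{the distances from $z$ to the walls of $B_\iota$},
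\]
where $z,z'\in V$ and $\m\in\Gamma_T$. There are at most $C_1$ of them. So for some $s\in[K_1h,K_1^{2C_1+1}h]$, none lies in $(s,K_1^2s)$. We take $K=2K_1^{2C_1+3}$, so that $K_1^2s\le Kh/2$.

Choose a maximal subset of $V$ whose mutual distances exceed $s$. The balls $U_z=\{x\in\R^n:|x-z|\le K_1s\}$ about its points are disjoint. Outside them, $\nu[E_\iota,B_\iota]=O(e^{-h})$ by Lemma \ref{vertex}.

Fix one center $z$. We may assume that $\Log B_\iota$ comes within $2K_1s$ of $z$, since otherwise our function vanishes on $U_z$. Then $z_i\ge Kh/2$ for $i\in T$. Enlarge $B_\iota$ to a box $B^*$ by deleting the walls at distance more than $s$ from $z$. The two boxes agree where $|\Log y-z|\le2K_1s$.

\smallskip\noindent{\bf Step 2: a profile.}
Say that $(\m,j)$ has type $+$, $0$ or $-$ according as $\m\cdot z-\lambda_j$ is at least $K_1^2s$, lies in $[-s,s]$, or is at most $-K_1^2s$. Project the vector $(z,(\lambda_j)_{\lambda_j<\infty})$ onto the rational subspace on which $\m\cdot z=\lambda_j$ for all pairs of type $0$. It moves by at most $Cs$. So its entries stay positive, and the forms $\m\cdot z-\lambda_j$ of type $\pm$ keep their signs. Approximating by a rational point of the subspace and clearing denominators, we find $v\in\N^T$ and $\rho_j\in\N$ such that
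\[
\text{the sign of $\m\cdot v-\rho_j$ is the type of $(\m,j)$, whenever $\lambda_j<\infty$.}
\]
Choose a polynomial curve with $\beta(0)=0$ and $\ell_j\cdot\beta(\epsilon)=\epsilon^{\rho_j}\,\ell_j\cdot\beta$, the right side being zero if $\lambda_j=\infty$. Let $E$ be the profile with data $a,\theta,v,\beta(\cdot)$.

\smallskip\noindent{\bf Step 3: comparison.}
Expand $c_{\sigma,\m}=\sum_{j\le j_0}\alpha_j\ell_j$, where $j_0=j(c_{\sigma,\m})$. The coefficient of $y^\m$ in $\beta(\epsilon)\cdot P(\sigma a,\epsilon^{-v}y)$ is the Laurent polynomial
\begin{equation}\label{laurent}
\sum_{j\le j_0,\ \lambda_j<\infty}\alpha_j\,\epsilon^{\rho_j-\m\cdot v}\,\ell_j\cdot\beta .
\end{equation}
Its value at $\epsilon=1$ is $\gamma_{\sigma,\m}$. Split this value as $\gamma^+_\m+\gamma^0_\m+\gamma^-_\m$ according to the type of $(\m,j)$. Then
\[
e^{\m\cdot z}|\gamma^-_\m|\le e^{Ch-K_1^2s},\qquad e^{\m\cdot z}|\gamma^0_\m|\le e^{Ch+s},\qquad e^{\m\cdot z}|\gamma_{\sigma,\m}|\ge e^{\m\cdot z-\lambda_{j_0}}.
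\]
For each $\sigma$ there are two cases.

Suppose that $(\m,j_0)$ has type $+$ for some $\m$. Then $\gamma^+_\m\ne0$, so \eqref{laurent} has a pole at $0$ and $\sigma$ does not occur in $E$. By \eqref{vdc}, this $\sigma$ contributes $O(e^{-h})$ to $\nu[E_\iota,B_\iota]$ on $U_z$.

Otherwise no term of type $+$ occurs, because the $\lambda_j$ decrease. Then $Q_\sigma=\sum\gamma^0_\m y^\m$, and this differs from $Q_{\gamma_\sigma}$ by $O(e^{-h})$ where $|\Log y-z|\le2K_1s$. If $\gamma^0_\m\ne0$, then $(\m,j_0)$ has type $0$, and so $e^{\m\cdot z}|\gamma^0_\m|\ge e^{-s}/2$. Therefore all walls and vertices of $Q_\sigma$ and $B^*$ are within distance $Cs$ of $z$.

We conclude that $\nu[E_\iota,B_\iota]=\nu[E,B^*]+O(e^{-h})$ on $U_z$. By Lemma \ref{vertex}, $|\nu[E,B^*](x)|\lesssim e^{-c|x-z|}$ off $U_z$. By \eqref{moments}, the moments about $z$ of $1_{U_z}\nu[E,B^*]$ of degree less than $r-\kappa^*$ are $O(e^{-h})$. We remove them by subtracting a function of size $O(e^{-h})$ supported in the unit ball about $z$.
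\end{proof}

\subsection{Projection to a Line}
Fix $\omega\in\R^n$ with $|\omega|=\frac12$ and $\omega\cdot w\ne0$ for all $w\in W$. Let $\omega_*$ denote the push-forward of densities by $x\mapsto\omega\cdot x$, and let $\psi_0=\omega_*\psi$. Define
\begin{equation}\label{defg}
g_{B,\xi}(k)=\sum_{t\in B\cap\Z^n}\frac{e(\xi\cdot P(t))}{[t]}\,\psi_0^{(\kappa^*)}(k-\omega\cdot\Log t),\qquad k\in\R .
\end{equation}
With $r'=r-\kappa^*\ge1$ and $c_\omega=\prod_{w\in W}(\omega\cdot w)^{-1}$, we have $g_{B,\xi}^{(r')}=c_\omega\,\omega_*\nu_{B,\xi}$.

We need an elementary inequality. If $|g|\le\delta$ on at least half of an interval $I$, then
\begin{equation}\label{taylor}
\sup_I|g|\lesssim\delta+|I|^{r'-1}\int_I|g^{(r')}| .
\end{equation}
To see this, subtract the Taylor polynomial of degree $r'-1$. Then bound that polynomial by interpolation at $r'$ points, separated by $\gtrsim|I|$, at which $|g|\le\delta$.

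\begin{proposition}\label{gsparse}
For $L\ge1$ we have $\big|\{k\in\R:|g_{B,\xi}(k)|>e^{-L}\}\big|\lesssim L$.
\end{proposition}

\begin{proof}
By the vanishing moments, $c_\omega\,\omega_*\nu_L=g_L^{(r')}$ for a function $g_L$ supported in $O(1)$ intervals of length $O(L)$. The difference $\nu_{L+1}-\nu_L$ is $O(e^{-L/2})$ and is supported in a set of measure $O(L^n)$. Hence
\[
\|\nu_{L+1}-\nu_L\|_1+\|\nu_{B,\xi}-\nu_L\|_1\lesssim e^{-L/3}.
\]
Apply \eqref{taylor} with $\delta=0$ on intervals of length $CL$. This gives $\|g_{L+1}-g_L\|_\infty\lesssim e^{-L/4}$. It also gives $\|g_{B,\xi}-g_L\|_\infty\lesssim e^{-L/4}$ once $L$ exceeds the length of the support of $g_{B,\xi}$. By telescoping, the last bound holds for all $L\ge1$. Now replace $L$ by $CL$.
\end{proof}

\section{Twisted Transforms}\label{stw}

For $\tau\in\R^n$ and a bounded box $B$, let
\[
M^\tau_B(\xi)=\sum_{t\in B\cap\Z^n}\frac{e(\xi\cdot P(t))}{[t]}\,e^{i\tau\cdot\Log t}.
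\]

\begin{theorem}\label{twist}
For every $P$ of degree at most $D$, every $|\tau|\le1$ and $1<p<\infty$,
\[
\|M_B^\tau\|_{M_p}\le C(n,D,p)\prod_{w\in W}|w\cdot\tau|^{-1}.
\]
\end{theorem}

\begin{proof}
Composing a trigonometric polynomial with a homomorphism of tori does not increase its $M_p$ norm. So we may take $P=(t^\m)_{\m\in\Gamma}$, and we write $\eta$ for the frequency. Put
\[
m_B(\eta)=\int e^{i\tau\cdot x}\nu_{B,\eta}(x)\,dx=\prod_{w\in W}(-iw\cdot\tau)\Big(\int e^{i\tau\cdot x}\psi(x)\,dx\Big)M_B^\tau(\eta).
\]
The integral in parentheses has modulus at least $\cos1$. So we must prove $\|m_B\|_{M_p}\lesssim1$.

We use induction on $n$, starting from the trivial case of no variables. Let $B(R)$ be the part of $B$ where all $|t_i|\ge e^R$. On the rest of $B$, freeze the first variable that is smaller than $e^R$. Up to signs, the set $W$ for the remaining variables is contained in $W$. Hence
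\begin{equation}\label{smallpart}
\|m_B-m_{B(R)}\|_{M_p}\lesssim R .
\end{equation}
Fix $A\in\N$, let $R$ be large, and put $\delta=R^{-A}$. By \eqref{smallpart} and Lemma \ref{interp}, it suffices to construct $\tilde m$ with
\begin{equation}\label{goal}
\|\tilde m\|_{M_p}\lesssim R^{2n+1}\quad(1<p<\infty),\qquad\|m_{B(R)}-\tilde m\|_\infty\lesssim\delta R^n .
\end{equation}

\smallskip\noindent{\bf Step 1: a multiplier on $\R^\Gamma$.}
Let $\lambda=\lambda(x,\gamma)$ run through the functions $\m\cdot x+\log|\gamma_\m|$, $\m\in\Gamma$, and the functions $x_i-\log\rho$ that define the walls of $B(R)$. Call a set $I$ of these functions \emph{full} if their gradients in $x$ span $\R^n$. With $\chi(-\infty)=0$, put
\[
\Omega(x,\gamma)=\sum_{I\text{ full}}\ \prod_{\lambda\in I}\chi(\lambda/R)\prod_{\lambda\notin I}\big(1-\chi(\lambda/R)\big).
\]
Then $0\le\Omega\le1$, and $\Omega=1$ for $x$ within $cR$ of $V(\gamma,B(R))$. The support of $\Omega(\cdot,\gamma)$ has measure $O(R^n)$. We claim that
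\[
\Phi(\gamma)=\int e^{i\tau\cdot x}\,\nu[e(Q_\gamma),B(R)](x)\,\Omega(x,\gamma)\,dx
\]
satisfies $\|\Phi\|_{M_p(\R^\Gamma)}\lesssim R^{2n}$.

Expanding the products, we may replace $\Omega$ by $\Pi_x(\gamma)=\prod_{\lambda\in I}\chi(\lambda/R)$ with $I$ full. By averaging, we may replace the integral by a sum over a translate of $\Z^n$. Let $\tilde\Pi_x=\prod_{\lambda\in I}\chi(\lambda/2R)$, so that $\tilde\Pi_x\Pi_x=\Pi_x$. Each $\gamma$ lies in the support of $\tilde\Pi_x$ for only $O(R^n)$ lattice points $x$. By the Marcinkiewicz theorem, $\sum_x\pm\Pi_x$ and $\sum_x\pm\tilde\Pi_x$ have $M_p$ norm $O(R^n)$ for all choices of signs. So the two associated square functions have norm $O(R^n)$ on $L^p$, $1<p<\infty$.

Next, $\gamma\mapsto\nu[e(Q_\gamma),B(R)](x)$ is the Fourier transform of a measure $\mu_x$ of bounded mass. Convolution with $|\mu_x|$ is dominated by the maximal operator of Theorem \ref{tRS}. Hence $(f_x)\mapsto(\mu_x*f_x)$ is bounded on $L^p(\ell^p)$ and on $L^p(\ell^\infty)$. By interpolation and duality it is bounded on $L^p(\ell^2)$ for all $1<p<\infty$. Applying these three estimates to $\sum_xe^{i\tau\cdot x}\tilde\Pi_x\hat\mu_x\Pi_x$ proves the claim.

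\smallskip\noindent{\bf Step 2: the major arcs.}
Take $\cR\subset\Q^\Gamma$ from Theorem \ref{tIW}. Let $\mathcal A(\eta)$ be the average of $e(Q_\eta(t))$ over $1\le t_i\le\lceil e^{R^{1/3}}\rceil$, so that $\|\mathcal A\|_{M_p}\le1$. Then
\[
\tilde m(\eta)=\mathcal A(\eta)\sum_{\vartheta\in\cR}(\chi_R\Phi)(\eta-\vartheta)
\]
satisfies the first bound in \eqref{goal}. For the second, note that \eqref{nusparse} gives
\begin{equation}\label{minint}
\int\min(|\nu_{B(R),\eta}|,C\delta)\lesssim\delta R^n .
\end{equation}

If $\eta$ is not within $\varepsilon_R/2$ of $\cR$ in the maximum norm, then $\tilde m(\eta)=0$, and $\nu_{B(R),\eta}=O(\delta)$ by Lemma \ref{weyl}. So \eqref{minint} applies.

Let $\eta=\vartheta+\gamma$ with $\vartheta\in\cR$ and $|\gamma_\m|\le\varepsilon_R/2$. The denominator of $\vartheta$ is at most $e^{R^{1/4}}$. Therefore $\mathcal A(\eta)=G(\vartheta)+O(\delta)$, and \eqref{exact} holds when all $x_i\ge R-1$. Moreover $\nu[e(Q_\gamma),B(R)](x)=O(e^{-cR})$ wherever $\chi_R(\gamma)\Omega(x,\gamma)\neq1$, by \eqref{vdc} and Lemma \ref{vertex}. So Lemma \ref{arc} gives, for all $x$,
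\[
\nu_{B(R),\eta}(x)=\mathcal A(\eta)\,\chi_R(\gamma)\,\Omega(x,\gamma)\,\nu[e(Q_\gamma),B(R)](x)+O(\delta).
\]
Integrate this against $e^{i\tau\cdot x}$ on the support of $\Omega(\cdot,\gamma)$, and use \eqref{minint} on its complement. This proves \eqref{goal}.
\end{proof}

\section{Proof of Sufficiency}\label{ssuf}

In this section we prove
\begin{equation}\label{upper}
\|M_B\|_{M_p}\lesssim(\log N)^{\kappa^*}\qquad\text{for $B\subset[-N,N]^n$, $N\ge3$ and $1<p<\infty$.}
\end{equation}
For $\zeta\in\R$ put
\begin{equation}\label{mzeta}
m_B^\zeta(\xi)=\int g_{B,\xi}(k)e^{i\zeta k}\,dk=(-i\zeta)^{\kappa^*}\Big(\int\psi_0(k)e^{i\zeta k}\,dk\Big)M_B^{\zeta\omega}(\xi).
\end{equation}

\begin{proposition}\label{induct}
Let $a\in\N^S$, let $B_T\subset\R^T$ be a bounded box, and let $B=\{|t_i|=a_i,\ i\in S\}\times B_T$. Then for $|\zeta|\le1$ and $1<p<\infty$,
\[
\big\|[a]\,m^\zeta_B\big\|_{M_p}\lesssim(2+\log[a])^{\alpha_0+|T|},\qquad\alpha_0=2r+2^n|\Gamma| .
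\]
\end{proposition}

\begin{proof}
We use induction on $|T|$, the case $T=\emptyset$ being trivial. Fix $A\in\N$. Let $R\ge2+\log[a]$ be a large integer and $\delta=R^{-A}$. Let $B'$ be the part of $B$ where $|t_i|\ge e^R$ for all $i\in T$. Freezing one more variable on $B\setminus B'$, the induction hypothesis gives
\begin{equation}\label{smallpart2}
\big\|[a](m^\zeta_B-m^\zeta_{B'})\big\|_{M_p}\lesssim R\cdot R^{\alpha_0+|T|-1}.
\end{equation}
Write $\nu=[a]\nu_{B',\xi}$ and $g=[a]g_{B',\xi}$. Then $|\nu|\lesssim1$. Since $[a]\le e^R$, the bounds in \eqref{nusparse} and Proposition \ref{gsparse} hold for $\nu$ and $g$ when $L\ge R$. Hence, for $\delta'\ge e^{-R}$,
\begin{equation}\label{mins}
\int\min(|\nu|,\delta')\lesssim\delta'R^n,\qquad\int\min(|g|,\delta')\lesssim\delta'R .
\end{equation}
Also $|g|\le e^{-R}$ on half of every interval of length $CR$, so by \eqref{taylor},
\begin{equation}\label{glocal}
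|g(k)|\lesssim e^{-R}+R^{r}\int_{\{|\omega\cdot x-k|\le CR\}}|\nu(x)|\,dx .
\end{equation}

\smallskip\noindent{\bf Step 1: the positions of the vertices as multipliers.}
Take $\cR\subset\Q$ from Theorem \ref{tIW} in dimension one. Define the real periodic function
\[
\Lambda(\eta)=\sum_{\vartheta\in\cR}\chi_R(\eta-\vartheta)\log|\eta-\vartheta|,
\]
with $\Lambda=0$ on $\cR$. For $|\tau|\le1/R$, the function $m(\gamma)=e^{i\tau\chi_R(\gamma)\log|\gamma|}-1$ is supported in $[-\varepsilon_R/2,\varepsilon_R/2]$ and satisfies $|m(\gamma)|+|\gamma m'(\gamma)|\lesssim1$. Mikhlin's theorem and Theorem \ref{tIW} give
\begin{equation}\label{Lambda}
\|e^{i\tau\Lambda}\|_{M_p}\lesssim R\qquad(|\tau|\le1/R).
\end{equation}
The same bound holds for $\xi\mapsto e^{i\tau\Lambda(\xi\cdot c)}$ with any $c\in\Z^d$, since this multiplier acts separately on the cosets of $\Z c$.

Let $\eta_{\sigma,\m}=\xi\cdot c_{\sigma,\m}$. Let $\vartheta_{\sigma,\m}$ be the point of $\cR$ within $\varepsilon_R/4$ of $\eta_{\sigma,\m}$ if there is one, and let $\vartheta_{\sigma,\m}=\eta_{\sigma,\m}$ otherwise. Then \eqref{exact} holds when $x_i\ge R-1$ for $i\in T$. Each nonzero $\gamma_{\sigma,\m}=\eta_{\sigma,\m}-\vartheta_{\sigma,\m}$ satisfies $\log|\gamma_{\sigma,\m}|=\Lambda(\eta_{\sigma,\m})$.

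Consider the equations $\m\cdot x+\Lambda(\eta_{\sigma,\m})=0$ in $\R^T$, together with the equations of the walls of $B'$ in the free variables. Solve every subsystem of $|T|$ independent equations, and add $\Log a$ to the solutions. We get points $z_1(\xi),\dots,z_J(\xi)$, with $J\lesssim1$. The numbers $k_j(\xi)=\omega\cdot z_j(\xi)$ are real affine functions of the $\Lambda(\xi\cdot c_{\sigma,\m})$, with bounded linear coefficients.

By Lemmas \ref{arc} and \ref{vertex}, $\nu(x)=O(\delta)$ at distance more than $R$ from all the $z_j$. So \eqref{mins} and \eqref{glocal} yield
\begin{equation}\label{gsize}
|g(k)|\lesssim R^{n+r}\ \text{ for all $k$},\qquad|g(k)|\lesssim\delta R^{n+r}\ \text{ if }\min_j|k-k_j|\ge CR .
\end{equation}

\smallskip\noindent{\bf Step 2: a trigonometric polynomial vanishing at the vertices.}
Let $\pm$ be the sign of $\zeta$, either sign if $\zeta=0$. Put
\[
\Psi(k)=\prod_{j=1}^J\Big(1-e^{\pm i(k-k_j(\xi))/R^2}\Big)^A=1+\sum_{l=1}^{AJ}b_l(\xi)\,e^{\pm ilk/R^2}.
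\]
We have $|\Psi|\lesssim1$ everywhere, and $|\Psi|\lesssim R^{-A}=\delta$ within $CR$ of each $k_j$. By \eqref{gsize}, $|g\Psi|\lesssim\min(|g|,\delta R^{n+r})$. Integrating $g(k)\Psi(k)e^{i\zeta k}$ and using \eqref{mins}, we obtain
\begin{equation}\label{key}
[a]\,m^\zeta_{B'}(\xi)=-\sum_{l=1}^{AJ}b_l(\xi)\,[a]\,m_{B'}^{\zeta\pm l/R^2}(\xi)+O(R^{n+r+1-A}).
\end{equation}

Each $b_l$ is a combination, with $O(1)$ bounded coefficients, of products $\prod_{\sigma,\m}e^{i\tau_{\sigma,\m}\Lambda(\xi\cdot c_{\sigma,\m})}$ with $\tau_{\sigma,\m}=O(R^{-2})$. By \eqref{Lambda}, $\|b_l\|_{M_p}\lesssim R^{2^n|\Gamma|}$. Next, $R^{-2}\le|\zeta\pm l/R^2|\le2$. So \eqref{mzeta} and Theorem \ref{twist}, applied to the maps $P(\sigma a,\cdot)$, give
\[
\big\|[a]\,m_{B'}^{\zeta\pm l/R^2}\big\|_{M_p}\lesssim R^{2r}.
\]
Thus the sum in \eqref{key} has $M_p$ norm $O(R^{\alpha_0})$. The implied constants depend on $A$, but $\alpha_0$ does not. In view of \eqref{smallpart2}, Lemma \ref{interp} with $h=2+\log[a]$ completes the induction.
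\end{proof}

\begin{proof}[Proof of \eqref{upper}]
With $S=\emptyset$, Proposition \ref{induct} gives $\|m_B^\zeta\|_{M_p}\lesssim1$ for $|\zeta|\le1$. Let $Y=C\log N$, with $C$ so large that $g_{B,\xi}$ is supported in $[-Y/4,Y/4]$. Trivially $\|m_B^\zeta\|_{M_p}\lesssim Y^n$ for all $\zeta$. Write $(-k)^{\kappa^*}\chi(k)/\kappa^*!=\int b(\zeta)e^{i\zeta k}\,d\zeta$ with a Schwartz function $b$. Integration by parts in \eqref{defg} shows that
\[
M_B=Y^{\kappa^*}\int b(\zeta)\,m_B^{\zeta/Y}\,d\zeta .
\]
Use the first bound for $|\zeta|\le Y$ and the trivial one for $|\zeta|>Y$.
\end{proof}

\section{Proof of Necessity}\label{snec}

In this section constants may depend on the profile. Put
\[
M^*(N)=1+\sup\big\{|M_B(\xi)|:\ \xi\in\R^d,\ B\subset[-N,N]^n\big\}.
\]

\begin{lemma}\label{limit}
Let $E$ be a profile with data $a,\theta,v,\beta(\cdot)$. There is a constant $K$ such that for large $R$, for $\epsilon=e^{-KR}$, and for every box $B$ with $\Log B\subset[-R,R]^T$,
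\[
[a]\,M_{\{|t_i|=a_i,\,i\in S\}\times\epsilon^{-v}B}\big(\theta+\beta(\epsilon)\big)=\int_BE(y)\frac{dy}{[y]}+O(e^{-R/2}).
\]
\end{lemma}

\begin{proof}
Insert $1=\int\phi(x-\Log u)\,dx$ into the sum, with a bump function $\phi$ on $\R^T$. Only the $x$ with $|x_i-KRv_i|\le R+1$ matter. Apply Lemma \ref{arc} with $\delta=e^{-R}$, $\vartheta_\m=\theta\cdot c_{\sigma,\m}$ and $\gamma_\m=\beta(\epsilon)\cdot c_{\sigma,\m}=O(\epsilon)$. Since $\vartheta$ has a fixed denominator, \eqref{exact} holds for large $K$.

Now substitute $\epsilon^{-v}y$ for $y$ in the integrals. If $Q_\sigma$ exists, the coefficients of the phase are those of $Q_\sigma$ up to $O(\epsilon)$. If it does not, some coefficient is $\gtrsim1/\epsilon$ in size, and \eqref{vdc} applies. For large $K$ the errors are $O(e^{-R})$ for each $x$. Integration in $x$ finishes the proof.
\end{proof}

A function $\Phi\in C_c^\infty(\R^T)$ is a superposition of indicator functions of rectangles contained in a cube about its support, with total weight $\|\prod_{i\in T}\partial_i\Phi\|_1$. This weight is invariant under dilation. So Lemma \ref{limit} implies, for every box $B$ and all large $R$,
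\begin{equation}\label{test}
\Big|\int_BE(y)\,\Phi\Big(\frac{\Log y}R\Big)\frac{dy}{[y]}\Big|\lesssim M^*(e^{CR}),
\end{equation}
uniformly for $\Phi$ in a bounded subset of $C_c^\infty(\R^T)$.

\begin{proof}[Proof of Main Theorems \ref{M1} and \ref{M2}]
We first show that $\kappa^*=\kappa(P)$. Let $E,w,j,B,\phi$ be as in \eqref{cross}. Take $\Phi(x)=\phi(x-x_jw/w_j)\chi(x_j)$. By invariance, the integral in \eqref{test} equals $R\,\cJ_R\int\chi$. By \eqref{upper}, $\cJ_R=O(R^{\kappa^*-1})$. Hence $\kappa(P)\le\kappa^*$, and Proposition \ref{kstar} gives equality. So \eqref{upper} is the upper bound in Main Theorem \ref{M2}.

For the lower bound we may assume $\kappa^*\ge1$. Integration by parts gives, for every profile, box and multi-index $\n$,
\begin{equation}\label{parts}
\int\nu[E,B](x)\,x^\n\chi(x/R)\,dx=(-1)^rR^{|\n|-r}\int_BE(y)\,\Phi_R\Big(\frac{\Log y}R\Big)\frac{dy}{[y]} .
\end{equation}
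Here the functions $\Phi_R(x)=\int\psi(u)\,\cD(x^\n\chi)(x+u/R)\,du$, $R\ge1$, form a bounded subset of $C_c^\infty$. By the minimality of $\kappa^*$, there are $E$, $B$ and $|\n|=r-\kappa^*$ for which the left side has a nonzero limit. Then \eqref{test} gives $M^*(e^{CR})\gtrsim R^{\kappa^*}$ for all large $R$. Since $\|m\|_\infty\le\|m\|_{M_p}$, this proves Main Theorem \ref{M2}, and Main Theorem \ref{M1} follows.
\end{proof}

\section{Proofs of Corollaries \ref{cgraph}, \ref{ctwo} and Main Theorem \ref{M3}}\label{scor}

\subsection{Proof of Corollary \ref{cgraph}}
Consider two truncations in which all $N_i\ge N$. The difference of their kernels is $\sum_t\varepsilon(t)\delta_{P(t)}/[t]$. Here $\varepsilon(t)\in\{0,\pm1\}$ depends only on $(|t_i|)$ and vanishes unless $\max|t_i|>N$. Split the sum according to the first index at which $|t_i|$ is largest, and fix the remaining variables $t'$. If $P$ is then constant in $t_i$, the terms $\pm t_i$ cancel. Otherwise $t_i\mapsto P(t)$ is at most $D$-to-one. So the $\ell^p$ norm of the difference is at most
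\[
C\sum_{t'\in\N^{n-1}}\frac{1}{[t']}\max(N,t'_1,\dots,t'_{n-1})^{-(1-1/p)},
\]
which tends to $0$ as $N\to\infty$. This proves (1). Part (2) follows from Main Theorem \ref{M1} and density.

For (3), let $P$ be a graph and let $\cH^P$ be bounded on $\ell^p$, hence on $\ell^2$. Multiplying its kernel by a character in the first $n$ coordinates translates the multiplier. Therefore, for every finitely supported $b$ on $\Z^n$,
\begin{equation}\label{wiener}
\sup_\xi\Big|\sum_{[t]\neq0}b(t)\frac{e(\xi\cdot P(t))}{[t]}\Big|\lesssim\|\hat b\|_{L^1(\mathbb T^n)}.
\end{equation}
For $\Phi\in C_c^\infty(\R^T)$ put $\mathcal E\Phi=\prod_{i\in T}(\partial_i^2-\partial_i)\Phi$. Integrating by parts in each variable,
\[
\Phi(\Log y)=\int\mathcal E\Phi(x)\prod_{i\in T}(1-e^{-x_i}|y_i|)_+\,dx .
\]
The triangle functions are positive definite. So $b(t)=1_{\{|t_i|=a_i,\,i\in S\}}\Phi(\Log(\epsilon^vt_T))$, where $t_T=(t_i)_{i\in T}$, satisfies $\|\hat b\|_1\lesssim\|\mathcal E\Phi\|_1$ uniformly in $\epsilon$. By \eqref{wiener} and Lemma \ref{limit}, every profile obeys
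\[
\Big|\int E(y)\,\Phi(\Log y)\frac{dy}{[y]}\Big|\lesssim\|\mathcal E\Phi\|_1 .
\]

Take $\Phi=(1_{\Log B}*\rho)\,\Phi_R(\cdot/R)$, where $\rho$ is a mollifier of product form and $\Phi_R$ is as in \eqref{parts}. Then $\|\mathcal E\Phi\|_1$ is bounded in $R$. Indeed, in each variable some derivative either falls on the first factor, which confines that variable to a fixed compact set, or produces a factor $1/R$. Letting $R\to\infty$ in \eqref{parts}, we get
\[
\int\rho(z)\Big(\int\nu[E,e^zB](x)\,x^\n\,dx\Big)dz=0\qquad(|\n|<r).
\]
The inner integral is continuous in $z$, by Lemma \ref{vertex} and dominated convergence. Shrinking $\rho$ to a point gives $\kappa^*=0$, that is, $\kappa(P)=0$. The converse is part (2). \qed

\subsection{Proof of Corollary \ref{ctwo}}
Suppose that $\xi\cdot P$ has an upper vertex $\m$ with two odd entries and normal $v$. Take $S=\emptyset$, $\theta=0$ and $\beta(\epsilon)=\epsilon^{v\cdot\m}\xi$. The profile is the one in Example \ref{exmono}, so $\kappa(P)=1$.

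Suppose that there is no such vertex. Only degenerate profiles with $S=\emptyset$ need attention. Such a profile has at most one phase $Q$, whose exponents are multiples of one primitive vector $\m_0$. These exponents have distinct values of $v\cdot\m$. By \eqref{face}, each of them is an upper vertex of some $\beta_k\cdot P$, and so has an even entry. If $\m_0$ has an even entry, then $Q$ is even in the corresponding variable. Otherwise only even multiples of $\m_0$ occur, and $Q$ is even in both variables. In either case $\cJ_R=0$. \qed

\subsection{Proof of Main Theorem \ref{M3}}
Suppose that $F(a)=0$ with $a\in\N^{n-2}$. Take $S=\{1,\dots,n-2\}$, $\theta=0$, $v=(1,1)$ and $\beta(\epsilon)=(0,\dots,0,\epsilon^2)$. The profile is
\[
E(y)=2^{n-3}\Big(e\big([a]y_{n-1}y_n\big)-e\big(-[a]y_{n-1}y_n\big)\Big).
\]
By Example \ref{exmono}, $\kappa(P)\ge1$.

Suppose that $F$ has no zero in $\N^{n-2}$. Since $F$ is even in each variable, it remains a nonzero polynomial after any freezing \eqref{frozen}. Consider a profile with $|T|\ge2$ that is degenerate in a direction $w$, and let $k=\sum_{i\in T}v_i$. If the monomial $[y]$ occurred in a phase $Q_\sigma$, the last entry of $\beta_k$ would be nonzero. Then $\beta_k\cdot P(\sigma a,\cdot)$ would contain the monomials of $F\cdot[t]^2$, whose exponents satisfy $v\cdot\m\ge2k$. So $Q_\sigma$ would not exist.

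Thus each $Q_\sigma$ is a linear form plus a polynomial that is even in every variable. If $w_j\ne0$, the linear form does not involve $y_j$. So $Q_\sigma$ is even in $y_j$, and $\cJ_R=0$. Hence $\kappa(P)=0$, and the first assertion follows from Main Theorem \ref{M1}.

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, there is a polynomial $U\in\Z[c,x_1,\dots,x_k]$ such that the set of $c\in\N$ for which $U(c,\cdot)$ has an integer zero is not computable. Every integer $x$ equals $s_1^2-s_2^2+s_3^2$ for some $s_i\in\N$: choose $s_3$ so that $s_3^2-x=2s_1+1$ with $s_1\ge1$, and let $s_2=s_1+1$. Substitute such an expression, in new variables, for each $x_i$. We obtain polynomials $F_c$ that are even in each variable, and $F_c$ has a zero in $\N^{3k}$ exactly when $U(c,\cdot)$ has an integer zero. So for $n\ge3k+2$, the set of $c$ for which $P_{F_c}$, or its graph, satisfies \eqref{problem} is not computable. The last assertion follows from Corollary \ref{cgraph}. \qed

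\end{document}
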